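\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\D}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{$C^0$ stability of trapped surfaces and of Penrose's singularity theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
	The trapping hypothesis in Penrose's singularity theorem involves first derivatives of the metric, and is classically known to be stable in the $C^1$ topology. We show that, under the null energy condition, the existence of trapped surfaces is stable in the $C^0$ topology. If $g$ has an outer trapped surface, then every smooth metric that is uniformly close to $g$ near this surface and satisfies the null energy condition has a smooth outer trapped surface nearby, in the same spacelike slice. This holds in spacetime dimensions $3$ to $8$, with no bound on any derivative of the perturbation. It follows that Penrose's theorem and strictly stable apparent horizons are $C^0$ stable. Examples show that neither the energy condition nor the strictness of trapping can be dropped.
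\end{abstract}

\section{Introduction}

This paper concerns the behavior of trapped surfaces under perturbations of a Lorentzian metric that are small only in the uniform norm. Let $(M,g)$ be a smooth time-oriented Lorentzian manifold of dimension $n+1$. Let $\Sigma\subset M$ be an embedded spacelike hypersurface, with future unit normal $T$ and second fundamental form $k$.

\begin{defn}\label{def:trapped}
	Let $S\subset\Sigma$ be a closed hypersurface with a unit normal $\nu$, called outward. Its null expansion is
	\[\theta=\dv_S(T+\nu)=H+\tr_Sk.\]
	We call $S$ outer trapped if $\theta<0$, and a marginally outer trapped surface (MOTS) if $\theta=0$. A MOTS is strictly stable if the variation of $\theta$ in the direction $\psi\nu$ is positive for some function $\psi>0$. The metric satisfies the null energy condition (NEC) if $\Ric(v,v)\geq0$ for all null vectors $v$.
\end{defn}

The interest of these notions comes from the following theorem. See \cite[Chapter 7]{Lee} for this formulation.

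\begin{theorem}[Penrose \cite{Penrose}]\label{thm:penrose}
	Suppose $(M,g)$ satisfies the NEC and $\Sigma$ is a connected noncompact spacelike Cauchy hypersurface. If a compact domain $K\subset\Sigma$ has smooth outer trapped boundary, then $(M,g)$ is future null geodesically incomplete.
\end{theorem}

The physical content of Theorem \ref{thm:penrose} rests on the fact that $\theta<0$ is an open condition, so that a singularity found in a symmetric model is still present after a perturbation. Since $\theta$ contains first derivatives of $g$, openness here refers to the $C^1$ topology; see Lerner \cite{Lerner} for a systematic study. However, a natural class of perturbations is not small in $C^1$. High-frequency gravitational waves converge uniformly to a background metric while their derivatives keep oscillating, see Burnett \cite{Burnett}, Huneau-Luk \cite{HL} and Luk-Rodnianski \cite{LR}. This leads to the question: \emph{can a perturbation that is small in $C^0$, and respects the energy condition, remove the trapped surfaces and the singularity?}

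The question belongs to the problem, going back to Hawking-Ellis \cite[Section 8.4]{HE}, of how many derivatives of the metric the singularity theorems really need. Theorem \ref{thm:penrose} was extended to $C^{1,1}$ metrics by Kunzinger-Steinbauer-Vickers \cite{KSV} and to $C^1$ metrics by Graf \cite{Graf}. These proofs use approximations that converge in $C^1$, for which the given surface stays trapped. Ketterer \cite{Ketterer} and Cavalletti-Manini-Mondino \cite{CMM1} characterized the NEC by optimal transport along null hypersurfaces. A Penrose theorem for continuous metrics is proved in \cite{CMM2}, where a synthetic form of trapping is part of the hypotheses. To our knowledge, none of the existing results produces a trapped surface from $C^0$ closeness alone. On the Riemannian side, it is known from Gromov \cite{Gromov14} and Bamler \cite{Bamler} that a sign on the scalar curvature can make up for missing derivative bounds.

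Our main theorem answers the question in the negative. We measure $C^0$ norms with a fixed Riemannian metric on $M$. A metric close to $g$ is always given the time orientation that agrees with that of $g$ along the surface in question.

\begin{theorem}\label{thm:main}
	Let $2\leq n\leq7$. Let $K\subset\Sigma$ be a closed domain whose boundary $S$ is smooth, compact and outer trapped for $g$. For every neighborhood $U$ of $S$ in $M$ there is $\eps>0$ with the following property. Suppose $h$ is a smooth Lorentzian metric on $U$ that satisfies the NEC and
	\[\|h-g\|_{C^0(U)}<\eps.\]
	Then there is a smooth domain $K'\subset\Sigma$, equal to $K$ outside a compact subset of $U$, whose boundary is outer trapped for $h$.
\end{theorem}

The metric $h$ is smooth, but $\eps$ does not depend on its derivatives. In particular, the second fundamental form of $\Sigma$ with respect to $h$ is not controlled. The original surface $S$ is in general not trapped for $h$, and the theorem is false without the NEC (see subsection \ref{subsec:examples}). The bound $n\leq7$ is used only for the regularity of perimeter minimizers in Section \ref{sec:smoothing}.

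Combining Theorem \ref{thm:main} with Theorem \ref{thm:penrose} gives the $C^0$ stability of the singularity.

\begin{cor}\label{cor:penrose}
	In the setting of Theorem \ref{thm:main}, assume that $K$ is compact and $\Sigma$ is connected and noncompact. Let $h$ be a smooth time-oriented metric on $M$ that satisfies the NEC and has $\Sigma$ as a spacelike Cauchy hypersurface. If $\|h-g\|_{C^0(U)}<\eps$, then $(M,h)$ is future null geodesically incomplete.
\end{cor}

The next consequence concerns apparent horizons. Strictly stable MOTS persist under smooth deformations of the data by the implicit function theorem, see Andersson-Mars-Simon \cite{AMS}. Under the NEC, uniform closeness is enough for existence.

\begin{cor}\label{cor:mots}
	Let $3\leq n\leq7$, and let $S\subset\Sigma$ be a connected strictly stable MOTS for $g$. For every neighborhood $U$ of $S$ in $M$ there is $\eps>0$ such that every smooth metric $h$ on $U$ with the NEC and $\|h-g\|_{C^0(U)}<\eps$ has a smooth closed embedded MOTS in $\Sigma\cap U$ homologous to $S$.
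\end{cor}

Finally, let $\mathcal R(g)\subset\Sigma$ denote the union of the interiors of all compact domains with smooth outer trapped boundary. This region cannot suddenly appear or grow in a uniform limit.

\begin{cor}\label{cor:region}
	Let $2\leq n\leq7$. Suppose $h_i$ are smooth metrics with the NEC, for which $\Sigma$ is spacelike, and $h_i\to g$ locally uniformly. Then each compact subset of $\mathcal R(g)$ is contained in $\mathcal R(h_i)$ for all large $i$.
\end{cor}

Thus, if vacuum spacetimes converge uniformly to a smooth spacetime in which matter has formed a trapped surface, then all but finitely many of them contain trapped surfaces.

\vspace{12pt}

We now describe the proof. Two things are stable in $C^0$: the causal relation, up to a small delay, and the area of a given tangent plane. By Raychaudhuri's equation, a light ray along which the area element has dropped keeps converging afterwards. It therefore suffices to find a light front for $h$ that loses area along almost every one of its rays. The front emitted by a fixed surface need not do this. Most of its rays may leave the front early, while the few survivors spread out.

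For this reason we let the emitting surface depend on $h$. We delay or advance each of its points until no part of the source illuminates more than $1+\delta$ times its share of a fixed screen. The source lies in a spacelike hypersurface, where tilting increases area. The screen is timelike, so that tilting decreases area. The uncontrolled slopes of the front then enter with the favorable sign at both ends, and the area drop of $g$ is inherited ray by ray. We never have to compare the affine parameters of $g$ and $h$, which may be very different. The resulting front is not smooth, and we replace its section with $\Sigma$ by a $\mu$-bubble that encloses it.

\vspace{12pt}

Section \ref{sec:setup} sets up coordinates and collects the estimates that depend only on the $C^0$ norm. In Section \ref{sec:front} we construct the front and bound its expansion. In Section \ref{sec:smoothing} we smooth it and prove Theorem \ref{thm:main}. Section \ref{sec:consequences} contains the proofs of the corollaries and the examples.

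\vspace{12pt}

\textbf{Notations.} We write $d=n-1=\dim S$. The metric induced by $g$ on $S$ is $g_S$, and $\mu$ is its area measure. Our sign conventions are $H=\dv_S\nu$ and $k(X,Y)=\langle\D_XT,Y\rangle$. In Sections \ref{sec:setup}--\ref{sec:smoothing}, the sets $I^\pm$ and $J^\pm$ refer to $h$. The phrase ``for $\eps$ small'' means for $\|h-g\|_{C^0}<\eps$, with $\eps$ independent of $h$.

\section{The Geometry Near a Trapped Surface}\label{sec:setup}

\subsection{Adapted coordinates}\label{subsec:coord}

Let $t$ be a smooth function near $S$ with $t=0$ and $Tt=1$ on $\Sigma$. Let $(z_0,x)\in\RR\times S$ be normal coordinates around $S$ in $(\Sigma,g)$, with $K=\{z_0\leq0\}$. From each point $(z_0,x)$ we issue the null geodesic of $g$ with velocity $T+\D z_0$, and we extend $z_0$ and $x$ to be constant along these geodesics. Set
\[z=z_0+t,\qquad u=t-z=-z_0.\]
Then $(t,z,x)$ are coordinates near $S$, and the geodesics are the integral curves of $\ell=\p_t+\p_z$. The level sets of $u$ are null hypersurfaces generated by $\ell$. Hence, for future $g$-causal vectors $v$,
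\begin{equation}\label{eq:du}
	du(v)\geq0,\quad\text{with equality only if $v$ is parallel to $\ell$.}
\end{equation}
At points of $S$ we have $\p_t=T$ and $\p_z=\nu$, so there $g$ equals $g_0=-dt^2+dz^2+g_S$.

Choose $\rho>0$ so that the coordinate box $\{|t|,|z|\leq2\rho\}$ lies in $U$, meets $\Sigma$ exactly in $\{t=0\}$, and satisfies $|g-g_0|\leq\frac1{20}$ in the operator norm of $dt^2+dz^2+g_S$. Let $\chi$ be a cutoff supported in this box and equal to $1$ near
\[Q=\{|t|,|z|\leq\rho\}.\]
We replace $g$ and $h$ by $\chi g+(1-\chi)g_0$ and $\chi h+(1-\chi)g_0$. These are metrics on $\RR^2\times S$, both within $\frac1{10}$ of $g_0$ for $\eps$ small. On $Q$, property \eqref{eq:du} and the NEC for $h$ still hold.

For both metrics, $\p_t$ is timelike, the level sets of $t$ are spacelike, and causal vectors satisfy $dz^2+|dx|^2\leq4dt^2$. So the level sets of $t$ are Cauchy hypersurfaces. We parametrize causal curves by $t$, and use the following standard facts \cite[Chapters 10 and 14]{ONeill}.
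\begin{itemize}
	\item[(C1)] The relation $q\in J^+(p)$ is closed, and the relation $q\in I^+(p)$ is open.
	\item[(C2)] A causal curve from $p$ to a point outside $I^+(p)$ is an unbroken null geodesic.
	\item[(C3)] For $p$ in a compact set and $s>0$ small (depending on $h$), the sets
	\[D^\pm(p,s)=I^\pm(p)\cap\{t=t(p)\pm s\}\]
	are smooth open balls that depend smoothly on $p$. Their boundaries are the sections of the light cone of $p$, and are orthogonal to its null geodesics.
\end{itemize}

\subsection{Two area densities}

Let $a,b$ be indices in the $S$ directions. With determinants taken relative to $g_S$, define
\[\alpha_h=\det\Big(h_{ab}-\frac{h_{az}h_{bz}}{h_{zz}}\Big)^{1/2},\qquad
\beta_h=\det\Big(h_{ab}-\frac{h_{at}h_{bt}}{h_{tt}}\Big)^{1/2}.\]

\begin{lemma}\label{lem:area}
	Let $Y_1,\dots,Y_d$ be vectors at a point whose Gram matrix $h(Y_a,Y_b)$ is positive semidefinite. Put $j=\det(h(Y_a,Y_b))^{1/2}$ and $j_0=|dx(Y_1)\wedge\dots\wedge dx(Y_d)|_{g_S}$.
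	\begin{itemize}
		\item[(i)] If $dt(Y_a)=0$ for all $a$, then $j\geq\alpha_h\,j_0$.
		\item[(ii)] If $dz(Y_a)=0$ for all $a$, then $j\leq\beta_h\,j_0$.
	\end{itemize}
\end{lemma}

\begin{proof}
	Let $e=\p_z$ in case (i) and $e=\p_t$ in case (ii). Write $Y_a=Y_a'+c_ae$ with $Y_a'\perp e$. The Gram determinant of the $Y_a'$ is $\alpha_h^2j_0^2$ in case (i) and $\beta_h^2j_0^2$ in case (ii). Moreover,
	\[h(Y_a,Y_b)=h(Y_a',Y_b')+h(e,e)c_ac_b.\]
	The claim follows since $h(\p_z,\p_z)>0>h(\p_t,\p_t)$, and the determinant is monotone on positive semidefinite matrices.
\end{proof}

The components $g_{az}$ and $g_{at}$ vanish on $S$. So $\alpha_g$ and $\beta_g$ both equal $\det(g_{ab})^{1/2}+O(t^2+z^2)$. On $S$ we have $\ell=T+\nu$, and the derivative of $\det(g_{ab})^{1/2}$ along $\ell$ is the null expansion $\theta(x)<0$ of $S$ for $g$. Therefore
\[\alpha_g(-2L,-2L,x)-\beta_g(-L,-L,x)=-L\theta(x)+O(L^2).\]
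We fix $L\in(0,\rho/10)$ so that this is positive for all $x\in S$. This is the only use of the trapping hypothesis.

The source will lie in $\{t=-2L\}$, and the screen is the timelike cylinder $W=\{z=-L\}$. We label their points by $x$ and the value of $u$:
\[p(x,a)=(-2L,\,-2L-a,\,x),\qquad w(y,b)=(-L+b,\,-L,\,y).\]
By continuity, we can fix $\delta,\sigma>0$ such that, for $\eps$ small,
\begin{equation}\label{eq:drop}
	\alpha_h\big(p(x,a)\big)\geq(1+\delta)^2\beta_h\big(w(y,b)\big)\qquad\text{whenever }\ |a|,\ |b|,\ \dist_S(x,y)\leq\sigma.
\end{equation}

\subsection{Uniform control of causal curves}

Let $R=\{-2L\leq t\leq0,\ |z|\leq3L\}$. A future causal curve that starts in $R$ stays in $Q$ as long as $t\leq0$. For a curve or an ordered pair of points, $\Delta u$ and $\Delta t$ denote the final value minus the initial value.

\begin{lemma}\label{lem:causal}
	There is $\eta_0>0$, and for each $\kappa\in(0,L)$ there is $r(\kappa)>0$, such that the following hold for $\eps$ small depending on $\kappa$.
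	\begin{itemize}
		\item[(a)] A future $h$-causal curve that starts in $R$ and ends in $\{t\leq0\}$ has $\Delta u\geq-\kappa$.
		\item[(b)] If $p,q\in R$ satisfy $\Delta t\geq L$, $\kappa\leq\Delta u\leq L$ and $\dist_S(x(p),x(q))\leq r(\kappa)$, then $q\in I^+(p)$.
		\item[(c)] If a curve as in (a) has $\Delta u\leq\eta_0$, then its projection to $S$ has length at most $\sigma$.
	\end{itemize}
\end{lemma}

\begin{proof}
	The $g$-causal vectors $v$ over $Q$ with $dt(v)=1$ form a compact set. By \eqref{eq:du} and $dx(\ell)=0$, there is $C$, independent of $\kappa$, such that on this set
	\[du(v)>-\frac\kappa{2L},\qquad |dx(v)|<\frac\sigma{4L}+C\,du(v).\]
	For $\eps$ small, both strict inequalities also hold for $h$-causal vectors over $Q$ with $dt(v)=1$. Integrating them gives (a), and (c) with $\eta_0=\sigma/2C$.

	For (b), join $p$ to $q$ by a path that is linear in $(t,z)$ and a shortest geodesic in $x$. Its velocity is $(1-s)\ell+s\p_t+X$, where $s=\Delta u/\Delta t\in[\kappa/2L,1]$ and $|X|\leq r(\kappa)/L$. The vectors $(1-s)\ell+s\p_t$ form a compact set of $g$-timelike vectors. So the path is $h$-timelike when $r(\kappa)$ and $\eps$ are small.
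\end{proof}

For the rest of the proof we fix
\[\eta=\min\{L/8,\ \sigma/2,\ \eta_0/2\}.\]

\section{Construction of a Converging Light Front}\label{sec:front}

\subsection{Choice of the source}

For a compact set $P\subset\{t=-2L\}$, consider the pairs that realize a first arrival on the screen:
\[\T(P)=\big\{(p,w)\in P\times W:\ w\in J^+(p)\setminus I^+(P)\big\}.\]
By (C1), if $P_i\to P$ in the Hausdorff sense, then limits of pairs in $\T(P_i)$ belong to $\T(P)$. Since the lines $b\mapsto w(y,b)$ are timelike,
\begin{equation}\label{eq:unique}
	\text{each of these lines contains at most one point of }J^+(P)\setminus I^+(P).
\end{equation}

\begin{prop}\label{prop:source}
	For $\eps$ small, there is a compact set $P\subset\{t=-2L,\ 0\leq u\leq\eta\}$ with $x(P)=S$, and a finite Borel measure $\pi$ on $\T(P)$, such that for all Borel sets $B\subset S$,
	\begin{equation}\label{eq:marginals}
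		\pi\{x(w)\in B\}=\mu(B),\qquad \pi\{x(p)\in B\}\leq(1+\delta)\mu(B).
	\end{equation}
\end{prop}

\begin{proof}
	Let $r_0=r(\eta/4)$, and let $v_0>0$ be the least measure of a ball of radius $r_0/2$ in $S$. Fix $\kappa\in(0,\eta/4)$ so small that
	\begin{equation}\label{eq:kappa}
		(1+\delta)^{-\lfloor\eta/8\kappa\rfloor}\mu(S)<v_0.
	\end{equation}
	We take $\eps$ such that Lemma \ref{lem:causal} applies to the three values $\kappa$, $\eta/4$ and $\eta$.

	\vspace{6pt}
	\textit{Step 1: finitely many sources.} Partition $S$ into Borel sets $C_1,\dots,C_N$ with measures $\mu_j>0$ and diameters less than $\min\{r(\kappa),r_0/2\}$. Pick $x_j\in C_j$. For $a\in[0,\eta]^N$ let
	\[p_j=p(x_j,a_j),\qquad P(a)=\{p_1,\dots,p_N\},\qquad V_j(a)=W\cap J^+(p_j)\setminus I^+(P(a)).\]
	If $y\in C_i$, then $w(y,a_i+\kappa)\in I^+(p_i)$ by Lemma \ref{lem:causal}(b). So the line over $y$ has a first point $w(y,b)$ in $J^+(P(a))$, and this point lies in some $V_j(a)$. Using also Lemma \ref{lem:causal}(a), we obtain
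	\begin{equation}\label{eq:sandwich}
		a_j-\kappa\leq b\leq a_i+\kappa\qquad\text{whenever } w(y,b)\in V_j(a),\ y\in C_i.
	\end{equation}
	In particular, the $V_j(a)$ are closed subsets of a fixed compact set. By \eqref{eq:unique}, $x$ maps their union homeomorphically onto $S$.

	Let $\mathcal M(a)$ be the set of vectors $(\pi_1(W),\dots,\pi_N(W))$, where the $\pi_j$ are measures supported in $V_j(a)$ with $\sum_jx_*\pi_j=\mu$. This is a convex subset of the simplex $\mathcal S=\{m_j\geq0,\ \sum m_j=\mu(S)\}$. It is nonempty, since we may lift $\mu$ to $\bigcup V_j(a)$ and assign each point to the first $V_j(a)$ containing it. The graph of $\mathcal M$ is closed, by (C1) and weak compactness of measures. Define a continuous map $f:[0,\eta]^N\times\mathcal S\to[0,\eta]^N$ by
	\[f_j(a,m)=\min\big\{\eta,\ \max\{0,\ a_j+m_j-(1+\delta)\mu_j\}\big\}.\]
	By Kakutani's fixed point theorem \cite{Kakutani}, applied to $(a,m)\mapsto\{f(a,m)\}\times\mathcal M(a)$, there is a pair with $a=f(a,m)$ and $m\in\mathcal M(a)$. It satisfies
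	\begin{equation}\label{eq:fixed}
		a_j>0\ \Rightarrow\ m_j\geq(1+\delta)\mu_j,\qquad a_j<\eta\ \Rightarrow\ m_j\leq(1+\delta)\mu_j.
	\end{equation}
	Let $\pi_j$ be measures that realize $m$.

	\vspace{6pt}
	\textit{Step 2: $a_j<\eta$ for all $j$.} Put $G(s)=\sum_{a_j>s}\mu_j$. If $a_j>s$, then \eqref{eq:sandwich} shows that $x_*\pi_j$ is concentrated on the cells $C_i$ with $a_i>s-2\kappa$. So for $s\geq2\kappa$, \eqref{eq:fixed} gives
	\[(1+\delta)G(s)\leq\sum_{a_j>s}m_j\leq G(s-2\kappa).\]
	Iterating this inequality and using \eqref{eq:kappa}, we find $G(\eta/4)<v_0$.

	Suppose that $a_j=\eta$ for some $j$. Then $m_j>0$, so $V_j(a)$ contains a point $w(y,b)$, and $b\geq3\eta/4$ by \eqref{eq:sandwich}. Let $C_i$ be any cell that meets the ball $B(y,r_0/2)$. Then $\dist_S(x_i,y)\leq r_0$, so Lemma \ref{lem:causal}(b) gives $w(y,a_i+\eta/4)\in I^+(p_i)$. Hence $b\leq a_i+\eta/4$, and $a_i\geq\eta/2$. These cells cover the ball, so $G(\eta/4)\geq v_0$. This is a contradiction.

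	\vspace{6pt}
	\textit{Step 3: passing to the limit.} By Step 2 and \eqref{eq:fixed}, we have $m_j\leq(1+\delta)\mu_j$ for all $j$. The measure $\sum_j\delta_{p_j}\otimes\pi_j$ is supported in $\T(P(a))$. Its $x(w)$-marginal is $\mu$, and its $x(p)$-marginal is at most $(1+\delta)\sum_j\mu_j\delta_{x_j}$. We now keep $h$ fixed and let the diameters of the cells tend to zero. Along a subsequence, the sets $P(a)$ converge in the Hausdorff sense and the measures converge weakly. The limits $P$ and $\pi$ have the stated properties.
\end{proof}

\textbf{Notes.} Proposition \ref{prop:source} is a relaxed form of a generated Jacobian equation in the sense of Trudinger \cite{Trudinger}. Approximation by finitely many sources is a classical device in reflector problems, see Caffarelli-Oliker \cite{CO}. The map $f$ imitates price adjustment in equilibrium theory. The slack $\delta$ is what yields the bound in Step 2 without any derivative of $h$.

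\subsection{The expansion of the front}

From now on $h$, $P$ and $\pi$ are fixed, and \emph{constants may depend on $h$}. The normal $T$, the form $k$ and all null expansions refer to $h$. Set
\[\Sigma_0=\{t=0,\ |z|<L\},\qquad O=\Sigma_0\cap I^+(P),\qquad F=\Sigma_0\cap J^+(P)\setminus I^+(P).\]
Since $x(P)=S$, Lemma \ref{lem:causal}(a) and (b) with $\kappa=\eta$ give, as subsets of $\Sigma_0$,
\begin{equation}\label{eq:location}
	\{z\leq-2\eta\}\subset O\subset O\cup F\subset\{z\leq\eta\}.
\end{equation}
In the same way, every point of $W\cap J^+(P)\setminus I^+(P)$ has $|u|\leq2\eta$.

A \emph{generator} is a null geodesic $\gamma:[-2L,0]\to Q$ from a point of $P$ to a point of $F$. By (C2), every point of $F$ is the endpoint of a generator, and generators are disjoint from $I^+(P)$. Each generator meets $W$, and does so only at times in $(-2L,0)$. By \eqref{eq:location} it has $\Delta u\leq2\eta\leq\eta_0$. So Lemma \ref{lem:causal}(c) and \eqref{eq:drop} imply
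\begin{equation}\label{eq:drop2}
	\alpha_h(\gamma(-2L))\geq(1+\delta)^2\beta_h(\gamma(\tau))\qquad\text{whenever }\gamma(\tau)\in W.
\end{equation}

The next lemma is a familiar property of achronal boundaries, compare Chru\'sciel-Delay-Galloway-Howard \cite{CDGH}. We include the short proof.

\begin{lemma}\label{lem:lipschitz}
	For each $t_0\in(-2L,0)$ there is $C$ such that any two generators satisfy
	\[\dist(\gamma(0),\tilde\gamma(0))\leq C\dist(\gamma(t_0),\tilde\gamma(t_0)),\]
	where distances are measured with $dz^2+g_S$.
\end{lemma}

\begin{proof}
	By compactness we may assume that $y=\gamma(t_0)$ and $\tilde y=\tilde\gamma(t_0)$ lie well inside one of finitely many coordinate charts of $\{t=t_0\}$. Fix a small $s>0$. By (C3), the domains $D^+(\gamma(t_0-s),s)$ and $D^-(\gamma(t_0+s),s)$ are tangent at $y$, from opposite sides. They contain Euclidean balls $B(y-re,r)$ and $B(y+re,r)$ respectively. Here $r>0$ is independent of $\gamma$, and $e$ is the Euclidean unit normal of their common tangent plane. Define $\tilde e$ in the same way.

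	Since $\gamma(t_0-s)\in J^+(P)$ and $\tilde\gamma(t_0+s)\notin I^+(P)$, the balls $B(y-re,r)$ and $B(\tilde y+r\tilde e,r)$ are disjoint. The same holds with the two generators exchanged. Thus
	\[|r(e+\tilde e)\pm(\tilde y-y)|^2\geq4r^2\]
	for both signs. Adding the two inequalities gives $r|e-\tilde e|\leq|y-\tilde y|$. The velocity $\dot\gamma(t_0)$ is a smooth function of $(y,e)$, so the lemma follows from the smoothness of the geodesic flow.
\end{proof}

\begin{prop}\label{prop:expansion}
	There is $c>0$ with the following property. Let $Z\subset\Sigma_0$ be a $C^2$ hypersurface, not necessarily closed, with unit normal $\nu$. For $q\in Z$ let $\gamma_q$ be the null geodesic through $q$ in the direction $T+\nu$, and let
	\[A=\{q\in Z:\ \gamma_q|_{[-2L,0]}\text{ is a generator}\}.\]
	Then the null expansion of $Z$ is at most $-c$ almost everywhere on $A$.
\end{prop}

\begin{proof}
	The set $A$ is closed in $Z$, and the map $\Psi(q,t)=\gamma_q(t)$ is $C^1$. For an orthonormal basis $e_a$ of $T_qZ$, put
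	\[Y_a(t)=D_q\Psi(q,t)e_a,\qquad j_q(t)=\det\big(h(Y_a,Y_b)\big)^{1/2}.\]
	The $Y_a$ are tangent to the level sets of $t$ and orthogonal to $\dot\gamma_q$. Modulo $\dot\gamma_q$, they are the Jacobi fields of the null congruence normal to $Z$.

	\vspace{6pt}
	\textit{Step 1: removing a null set.} Let $q$ be a density point of $A$. By Lemma \ref{lem:lipschitz}, $D_q\Psi(q,t)$ is injective for every $t\in(-2L,0)$. Hence $j_q>0$ on $(-2L,0]$.

	Consider the open subset of $Z\times(-2L,0)$ where $j>0$. There the image of $D\Psi$ is the null hyperplane $\dot\gamma_q^\perp$, which differs from the timelike hyperplane $\ker dz$. So $\Psi^{-1}(W)$ is a $C^1$ submanifold of dimension $d$ in this open set. The critical points of its projection to $Z$ are the pairs $(q,t)$ at which $\gamma_q$ is tangent to $W$. By Sard's theorem for $C^1$ maps between manifolds of equal dimension, the critical values form a null set.

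	It therefore suffices to consider a density point $q\in A$ for which $\gamma_q$ crosses $W$ transversally at some time in $(-2L,0)$. The crossing time extends to a $C^1$ function $\tau$ on a neighborhood $V$ of $q$ in $Z$. Define $C^1$ maps $\Phi_0,\Phi_1:V\to S$ by
	\[\Phi_0(q')=x\big(\gamma_{q'}(-2L)\big),\qquad\Phi_1(q')=x\big(\gamma_{q'}(\tau(q'))\big).\]

	\vspace{6pt}
	\textit{Step 2: the area element drops.} Let $B\subset A\cap V$ be compact. Two generators that cross $W$ over the same point of $S$ cross it at the same point, by \eqref{eq:unique}. By Lemma \ref{lem:lipschitz} they then have the same endpoint. So $\Phi_1$ is injective on $B$.

	Now let $(p,w)\in\T(P)$ satisfy $x(w)=\Phi_1(q')$ for some $q'\in B$. By \eqref{eq:unique}, $w=\gamma_{q'}(\tau(q'))$. Follow a causal curve from $p$ to $w$, and then follow $\gamma_{q'}$ from $w$ to $q'$. Since $q'\notin I^+(p)$, (C2) shows that this is an unbroken null geodesic. Hence $p=\gamma_{q'}(-2L)$. From \eqref{eq:marginals} we obtain
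	\[\mu(\Phi_1(B))=\pi\{x(w)\in\Phi_1(B)\}\leq\pi\{x(p)\in\Phi_0(B)\}\leq(1+\delta)\mu(\Phi_0(B)).\]
	By the area formula, $\int_B|\det D\Phi_1|\leq(1+\delta)\int_B|\det D\Phi_0|$. The integrands are continuous and $q$ is a density point of $A$, so
	\[|\det D\Phi_1(q)|\leq(1+\delta)|\det D\Phi_0(q)|.\]
	The vectors $Y_a(\tau)+d\tau(e_a)\dot\gamma_q(\tau)$ are tangent to $W$ and project to $D\Phi_1(e_a)$. They have the same Gram matrix as the $Y_a(\tau)$, because $\dot\gamma_q$ is null and orthogonal to the $Y_a$. We apply Lemma \ref{lem:area}(ii) to these vectors, and Lemma \ref{lem:area}(i) to the $Y_a(-2L)$. Together with \eqref{eq:drop2}, this gives
	\begin{equation}\label{eq:jdrop}
		j_q(\tau)\leq\beta_h|\det D\Phi_1|\leq(1+\delta)\frac{\beta_h(\gamma_q(\tau))}{\alpha_h(\gamma_q(-2L))}\,j_q(-2L)\leq\frac{j_q(-2L)}{1+\delta}.
	\end{equation}

	\vspace{6pt}
	\textit{Step 3: the energy condition.} Let $\lambda$ be the affine parameter of $\gamma_q$ with $\lambda=0$ and velocity $T+\nu$ at $q$. Let $\lambda_0<\lambda_1<0$ correspond to the times $-2L$ and $\tau(q)$. By compactness, $|\lambda_0|\leq\Lambda_0$ for a constant $\Lambda_0$ independent of $Z$ and $q$. Put $\varphi=j_q^{1/d}$, so that $\varphi(0)=1$ and $\varphi'(0)=\theta(q)/d$. The congruence is normal to $Z$ and so has no vorticity. Since $\gamma_q$ lies in $Q$, Raychaudhuri's equation and the NEC give
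	\[\varphi''=-\frac1d\big(\Ric_h(\gamma_q',\gamma_q')+|\text{shear}|^2\big)\varphi\leq0\qquad\text{on }(\lambda_0,0].\]
	By \eqref{eq:jdrop} we have $\varphi(\lambda_0)\geq(1+\delta')\varphi(\lambda_1)$, where $\delta'=(1+\delta)^{1/d}-1$. By concavity, $\varphi$ is then decreasing on $[\lambda_1,0]$. So $\varphi(\lambda_1)\geq1$, and
	\[\varphi'(0)\leq\frac{\varphi(\lambda_1)-\varphi(\lambda_0)}{\lambda_1-\lambda_0}\leq-\frac{\delta'}{\Lambda_0}.\]
	The proposition holds with $c=d\,\delta'/\Lambda_0$.
\end{proof}

\section{Smoothing the Front}\label{sec:smoothing}

The set $F$ may have creases, and different sheets of it may touch. We remove these by a $\mu$-bubble in the sense of Gromov \cite{Gromov23}, with $O$ as an obstacle. Perimeters and volumes in this section are taken in $(\Sigma_0,h)$.

\subsection{A \texorpdfstring{$\mu$}{mu}-bubble with an obstacle}

\begin{lemma}\label{lem:bubble}
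	There is a domain $E\subset\Sigma_0$ with $\{z<-2\eta\}\subset E\subset\{z\leq2\eta\}$ whose boundary is a compact embedded hypersurface of class $W^{2,p}$ for all $p<\infty$, and has null expansion at most $-\min\{c,1\}$ almost everywhere.
\end{lemma}

\begin{proof}
	Let $X=\D z/|\D z|$ on $\Sigma_0$, and fix $\Lambda>1+\sup|\dv X|+n\sup|k|$. Let $E$ minimize
	\[\mathcal E(E)=\Per(E)+\Lambda|E|\]
	among sets with $O\subset E\subset\{z\leq L/2\}$. By \eqref{eq:location}, the set $E_0=\{z<2\eta\}$ is a competitor, so a minimizer exists. We will use the inequality
	\begin{equation}\label{eq:submod}
		\Per(E_1\cup E_2)+\Per(E_1\cap E_2)\leq\Per(E_1)+\Per(E_2).
	\end{equation}
	The divergence theorem for $X$ gives $\Per(E_0)-\Per(E\cup E_0)\leq\sup|\dv X|\cdot|E\setminus E_0|$. With \eqref{eq:submod} this yields $\mathcal E(E\cap E_0)\leq\mathcal E(E)-|E\setminus E_0|$. Hence $E\subset E_0$ up to a null set.

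	\vspace{6pt}
	\textit{Regularity.} Fix a small $s>0$. Then $O$ is the union of the sets $D^+(p,s)\cap\Sigma_0$ over $p\in J^+(P)\cap\{t=-s\}$. Choose countably many of these balls $D_1,D_2,\ldots\Subset\Sigma_0$ that cover $O\cap\{|z|\leq L/2\}$. By (C3), the outward unit normal of $D_i$ extends to a vector field of length at most $1$ whose divergence is bounded by a constant $C$ independent of $i$. So for any set $E'$ of finite perimeter,
	\[\Per(D_i)-\Per(E'\cap D_i)\leq C|D_i\setminus E'|.\]
	By \eqref{eq:submod}, $\Per(E'\cup D_i)\leq\Per(E')+C|D_i\setminus E'|$.

	Now suppose $E'\triangle E\Subset\{|z|<L/2\}$. Adding the balls one at a time and using lower semicontinuity, we obtain $\Per(E'\cup O)\leq\Per(E')+C|O\setminus E'|$. Since $E'\cup O$ is a competitor and $O\subset E$, it follows that
	\[\Per(E)\leq\Per(E')+(C+\Lambda)|E\triangle E'|.\]
	For $n\leq7$, a set with this property has a $C^{1,\alpha}$ embedded boundary with bounded distributional mean curvature, after modification on a null set; see \cite{Tamanini} and \cite[Part III]{Maggi}. The $L^p$ theory of elliptic equations \cite[Chapter 9]{GT} then shows that $\p E$ is of class $W^{2,p}$ for all $p<\infty$.

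	\vspace{6pt}
	\textit{The expansion.} The open set $O$ is contained in $E$, so it is disjoint from $\p E$. Outside the closed set $O\cup F$, variations of both signs are allowed. Hence $H=-\Lambda$ and $\theta\leq-1$ on $\p E\setminus F$.

	Let $q\in\p E\cap F$, and let $\gamma$ be a generator ending at $q$. The ball $D^+(\gamma(-s),s)$ lies in $O\subset E$ and has $q$ on its boundary. So it has the same outward normal $\nu$ at $q$ as $E$. By (C3), $\dot\gamma(0)$ is parallel to $T+\nu$.

	Locally $\p E$ is the graph of a $C^1$ function whose gradient is differentiable almost everywhere. Such a function agrees with a $C^2$ function outside a set of arbitrarily small measure \cite[3.1.15]{Federer}. Thus $\p E$ is covered, up to a null set, by countably many $C^2$ hypersurfaces $Z_i$. Almost everywhere on $Z_i\cap\p E$, the two hypersurfaces have the same normal and the same mean curvature. By the previous paragraph, almost every point of $Z_i\cap\p E\cap F$ belongs to the set $A$ of Proposition \ref{prop:expansion} for $Z_i$. Therefore $\theta\leq-c$ almost everywhere on $\p E\cap F$.
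\end{proof}

\subsection{Approximation by smooth surfaces}

\begin{proof}[Proof of Theorem \ref{thm:main}]
	Take $\eps$ small enough for Section \ref{sec:setup} and Proposition \ref{prop:source}. Let $E$ be given by Lemma \ref{lem:bubble}, put $c'=\min\{c,1\}$, and fix $p>d$.

	Choose a smooth vector field that points out of $E$ along $\p E$, and a smooth hypersurface $S_1$ that is $C^1$ close to $\p E$. In the coordinates given by the flow of the vector field, $\p E$ is the graph of a function $\phi_0\in W^{2,p}(S_1)$. The null expansion of the graph of $\phi$ has the form
	\[\theta[\phi]=-a^{ij}(y,\phi,\D\phi)\D^2_{ij}\phi+b(y,\phi,\D\phi),\]
	with smooth coefficients and $(a^{ij})>0$. Since $W^{2,p}\subset C^1$, the map $\Theta(\phi)=\theta[\phi]+\Lambda_1\phi$ is $C^1$ from a neighborhood of $\phi_0$ in $W^{2,p}$ to $L^p$, for any constant $\Lambda_1$. Its derivative at $\phi_0$ is
	\[\psi\mapsto-a^{ij}\D^2_{ij}\psi+\Lambda_1\psi+\mathcal B\psi,\]
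	where the $a^{ij}$ are continuous, and $\mathcal B$ is a first order operator with $L^p$ coefficients independent of $\Lambda_1$.

	For large $\Lambda_1$, the operator $-a^{ij}\D^2_{ij}+\Lambda_1$ is invertible and satisfies
	\[\|\psi\|_{W^{2,p}}+\Lambda_1\|\psi\|_{L^p}\leq C\|-a^{ij}\D^2_{ij}\psi+\Lambda_1\psi\|_{L^p},\]
	with $C$ independent of $\Lambda_1$ \cite[Chapter 9]{GT}. The embedding $W^{2,p}\subset C^1$ is compact, so for every $\zeta>0$ we have $\|\mathcal B\psi\|_{L^p}\leq\zeta\|\psi\|_{W^{2,p}}+C_\zeta\|\psi\|_{L^p}$. We may therefore fix $\Lambda_1$ so that $D\Theta(\phi_0)$ is invertible.

	We have $\Theta(\phi_0)\leq\Lambda_1\phi_0-c'$ almost everywhere, and $\phi_0$ is continuous. Mollification gives smooth functions $f_i\to\Theta(\phi_0)$ in $L^p$ with $f_i\leq\Lambda_1\phi_0-c'/2$. By the inverse function theorem, there are solutions of $\Theta(\phi_i)=f_i$ with $\phi_i\to\phi_0$ in $W^{2,p}$. They are smooth by elliptic regularity, and for large $i$,
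	\[\theta[\phi_i]=f_i-\Lambda_1\phi_i\leq\Lambda_1(\phi_0-\phi_i)-\frac{c'}2<0.\]
	The graph of $\phi_i$ bounds a smooth closed domain $E'$ in $\Sigma_0$ with $\{z\leq-L/2\}\subset E'\subset\{z<L/2\}$. The metric $h$ was not modified near $\Sigma_0$. So $K'=(K\setminus\Sigma_0)\cup E'$ has the required properties.
\end{proof}

\section{Consequences and Examples}\label{sec:consequences}

\subsection{Singularities and horizons}

\begin{proof}[Proof of Corollary \ref{cor:penrose}]
	The domain $K'$ given by Theorem \ref{thm:main} is compact, and its boundary is outer trapped for $h$. So Theorem \ref{thm:penrose} applies to $(M,h)$.
\end{proof}

For Corollary \ref{cor:mots} we need the existence theorem of Andersson-Metzger \cite{AM} and Eichmair \cite{Eichmair}. Let $\Omega$ be a compact connected domain in an initial data set of dimension $3\leq n\leq7$, whose boundary is the disjoint union of nonempty closed hypersurfaces $\p_-\Omega$ and $\p_+\Omega$. Suppose that $\theta<0$ on $\p_-\Omega$ for the normal pointing into $\Omega$, and $\theta>0$ on $\p_+\Omega$ for the normal pointing out of $\Omega$. Then $\Omega$ contains a smooth closed embedded MOTS homologous to $\p_-\Omega$.

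\begin{proof}[Proof of Corollary \ref{cor:mots}]
	Move $S$ slightly in the directions $\pm\psi\nu$. By strict stability, this gives surfaces $S_\pm$ with $\theta(S_-)<0<\theta(S_+)$ for $g$, which bound a collar of $S$ in $\Sigma\cap U$. Choose disjoint small neighborhoods $U_\pm\subset U$ of $S_\pm$ that avoid $S$.

	Theorem \ref{thm:main} replaces $S_-$ by a surface $S_-'\subset\Sigma\cap U_-$ with $\theta<0$ for $h$. Reversing both the time orientation and $\nu$ changes the sign of $\theta$ and preserves the NEC. So the same theorem replaces $S_+$ by a surface $S_+'\subset\Sigma\cap U_+$ with $\theta>0$ for $h$. Let $\Omega$ be the component containing $S$ of the region between $S_-'$ and $S_+'$. It is spacelike for $h$ when $\eps$ is small. The surface $S$ separates $\Omega$ into two parts, which are bounded by $S$ and by nonempty unions of components of $S_-'$ and $S_+'$ respectively. The existence theorem applies to $\Omega$.
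\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:region}]
	A compact subset of $\mathcal R(g)$ is a finite union of compact sets $B_j$, each contained in the interior of a compact domain $K_j$ with outer trapped boundary. Apply Theorem \ref{thm:main} to $K_j$, with a relatively compact neighborhood of $\p K_j$ that is disjoint from $B_j$. For large $i$ it gives a compact domain, outer trapped for $h_i$, whose interior contains $B_j$.
\end{proof}

\subsection{Sharpness of the hypotheses}\label{subsec:examples}

In the following remarks we use the coordinates of subsection \ref{subsec:coord}, with $U=\{|t|,|z|<\rho\}$. If $K'$ agrees with $K$ outside a compact subset of $U$, then $z$ attains its maximum over $K'\cap U$ at some point $q\in\p K'$. At this point, the null expansion of $\p K'$ is at least that of the level set $\{z=z(q)\}$ in $\Sigma$.

\begin{remark}
	Theorem \ref{thm:main} fails without the NEC, for every $g$ and $S$. Let $h=e^{2f}g$ with $f=s\sin(t/s^2)$, so that $h\to g$ uniformly as $s\to0^+$. The induced metric on $\Sigma$ is unchanged, while $k$ increases by $s^{-1}g|_\Sigma$. Hence every null expansion in $\Sigma$ increases by $d/s$. For small $s$, every $K'$ has $\theta(q)>0$.
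\end{remark}

\begin{remark}
	The hypothesis $\theta<0$ cannot be weakened to $\theta\leq0$, even if the conclusion is weakened in the same way. Let $g=-dt^2+dz^2+dx^2$ on $\RR^2\times T^d$, and let $S=\{t=z=0\}$. The metrics $h=-dt^2+(1+st)^2(dz^2+dx^2)$ satisfy the NEC because $\log(1+st)$ is concave. They converge to $g$ on $U$ as $s\to0^+$, and every $K'$ has $\theta(q)\geq d\,s>0$.
\end{remark}

\begin{remark}
	The surface has to move, even for vacuum metrics. Let $\Phi$ be a diffeomorphism that preserves $\Sigma$ and displaces a small patch of $S$ by $s^3\sin(x^1/s^2)$ in the $z$ direction. It can be chosen $C^1$ close to the identity, so that $h=\Phi^*g$ is uniformly close to $g$. The null expansion of $S$ for $h$ is that of $\Phi(S)$ for $g$, and it takes values of order $1/s$ of both signs.
\end{remark}

\end{document}
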